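# Infinite growth of Sobolev norms in the cubic defocusing nonlinear Schrödinger equation on almost every flat torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge3$ and $s>3/2$. We prove that, on almost every flat torus of dimension $d$, the cubic defocusing nonlinear Schrödinger equation has solutions that start arbitrarily small in $H^s$ and whose $H^s$ norm tends to infinity. Chen constructed such solutions on the square torus. On a typical torus the equation has no nontrivial four-wave resonance. We replace resonances by almost resonant interactions at high frequency, and cancel their detuning with harmonics of a one-dimensional solution.

## 1. Introduction

We study the equation
$$i\partial_tu=-\Delta u+|u|^2u \tag{1}$$
on a flat torus of dimension $d$. We describe the torus by its lattice of frequencies $\Gamma\subset\mathbb R^d$, so that
$$u=\sum_{k\in\Gamma}\hat u(k)e^{ik\cdot x},\qquad \|u\|_{H^s}^2=\sum_{k\in\Gamma}\langle k\rangle^{2s}|\hat u(k)|^2 .$$
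"Almost every" refers to Lebesgue measure on the Gram matrix of a basis of $\Gamma$. Four modes coupled by the nonlinearity are resonant exactly when they form a rectangle, possibly a degenerate one.

Mass and energy bound the $H^1$ norm. For higher norms, polynomial upper bounds go back to [Bo1, St]. Bourgain [Bo2] asked whether, in dimension two or higher, the $H^s$ norm of a periodic solution can be unbounded for $s>1$. Large finite growth from small data was obtained first.

**Theorem 1.1** ([CKSTT]). *Let $\Gamma=\mathbb Z^2$ and $s>1$. For all $\mu,K>0$, some solution of (1) starts with $H^s$ norm below $\mu$ and later exceeds $K$.*

Time estimates were given in [GK], and Guardia [Gu] added a convolution potential. On irrational rectangular tori, Giuliani and Guardia [GG] proved growth by any factor for almost every aspect ratio, and growth from small data for a set of ratios of positive Hausdorff dimension (see also [Gi]). Finite growth near one-dimensional solutions is proved in [GHHMP]. Unbounded orbits were found for modified equations [Ha] and on $\mathbb R\times\mathbb T^d$ [HPTV]. Recently Chen answered Bourgain's question on the square torus.

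**Theorem 1.2** ([Ch]). *Let $\Gamma=\mathbb Z^2$ and $s>1$. There are solutions of (1), with arbitrarily small data in $H^s$, such that $\|u(t)\|_{H^s}\to\infty$ as $t\to+\infty$.*

The lattices in these results contain orthogonal vectors. If the entries of the Gram matrix are rationally independent, no two nonzero vectors of $\Gamma$ are orthogonal. All four-wave resonances are then trivial, and restricting to a sublattice gives access to none of the results above. We answer Bourgain's question for such tori.

**Theorem 1.3.** *Let $d\ge3$. For almost every $\Gamma$ the following holds. For all $s>s_0>3/2$ and $\mu>0$, equation (1) has a solution $u\in C([0,\infty),H^s)$ with*
$$\|u(0)\|_{H^s}\le\mu,\qquad \sup_{t\ge0}\|u(t)\|_{H^{s_0}}\le\mu,\qquad \lim_{t\to+\infty}\|u(t)\|_{H^s}=\infty .$$

The condition on $\Gamma$ is explicit. After a rotation and a scaling we may write
$$\Gamma=\{k=(k_1,n):\ n\in\mathbb Z^{d-1},\ k_1\in\mathbb Z+\vartheta\cdot n\},\qquad |k|^2=k_1^2+G(n),$$
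with $\vartheta\in\mathbb R^{d-1}$ and $G$ a positive definite quadratic form. We call $n$ the *row* of $k$. Modes in the row $0$ are *axial*, and the others are *transverse*.

**Definition 1.4.** $\Gamma$ is *admissible* if, for every sublattice $L\subset\mathbb Z^{d-1}$ of finite index and every integer $\zeta\ge1$, there is a sequence $(v,N)\in L\times\mathbb N$ with $N\equiv1\pmod 5$, $N\to\infty$ and
$$G(v)-\frac{N^2}{25}\to\zeta,\qquad N\operatorname{dist}\Big(\vartheta\cdot v-\frac25,\ \mathbb Z\Big)\to0 .$$

**Theorem 1.5.** *Let $d\in\{2,3\}$ and let $\Gamma$ be admissible. Then the conclusion of Theorem 1.3 holds for all $s>s_0>d/2$.*

**Remark 1.6.** Each condition in Definition 1.4 has probability of order $1/N$, and there are about $N^{d-1}$ rows of size $N$. This is why Theorem 1.3 needs $d\ge3$. For $d=2$ the admissible lattices form a residual set, but we do not reach almost every two-dimensional torus. We also do not treat $1<s\le3/2$ when $d\ge3$, and we obtain no rate of growth.

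Our starting point is the idea of [Gu]. A potential barely moves the high eigenvalues, so a resonant set dilated to high frequency remains almost resonant. The dilation also separates the set from the low modes, which a partial normal form treats differently. Here the potential is produced by a one-dimensional solution of (1) itself. We dilate the whole lattice of rows, which removes the difficult transverse small divisors.

The overall architecture is that of [Ch]. A harmonic of an axial solution couples the sides of each right triangle of frequencies, each transfer ends on the axis, and decay of the transverse modes allows transfers to be concatenated. Approximating the torus to create almost resonances is the idea of [GG]. Three further ingredients deal with the absence of resonances:

- nested lattices of rows, whose almost resonant plane changes at each stage;
- axial harmonics at large prescribed time frequencies;
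- a congruence modulo $5$ that suppresses parasitic decays.

Theorem 1.3 can be compared with the result of Bernier and Camps [BC]. On flat tori satisfying a Diophantine condition, they prove that most small smooth solutions are stable for times longer than any inverse power of their size. Theorem 1.3 shows that the origin is nevertheless unstable on almost every torus of dimension $d\ge3$.

Section 2 states the intermediate results and deduces the main theorems. The remaining sections prove them.

## 2. Proof of Theorems 1.3 and 1.5

**Theorem 2.1.** *Almost every lattice is admissible if $d=3$. The admissible lattices form a residual set if $d=2$.*

This is proved in Section 3. With Theorem 1.5 it gives Theorem 1.3: for $d>3$, use functions whose frequencies lie in the span of three basis vectors. From now on $\Gamma$ is admissible, $d\in\{2,3\}$ and $s>s_0>d/2$.

Multiplying $u$ by a time-dependent phase, we replace (1) by
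$$i\partial_tu=-\Delta u+\big(|u|^2-2\langle|u|^2\rangle\big)u, \tag{2}$$
where $\langle\cdot\rangle$ applied to a function is its spatial mean. Axial functions form an invariant subspace, on which (2) is integrable. We identify them with their Fourier sequences and write $h^s$ for the corresponding Sobolev spaces.

We use the following properties of the Birkhoff map $\Phi$ [GrK] and of $\Psi=\Phi^{-1}$. Both are tangent to the identity at $0$. Analyticity refers to $(z,\bar z)$ as independent complex variables.

- **(B1)** $\Phi$ and $\Psi$ are bounded and analytic on a small ball of $\ell^1$, and on a small ball of $\ell^2$. On the latter, $\|\Psi(z)\|_{h^s}\le C\|z\|_{h^s}$. The same holds for $\Phi$, and for $s_0$.
- **(B2)** $\Phi-\mathrm{Id}$ and $\Psi-\mathrm{Id}$ are bounded and analytic from a small ball of $h^1$ to $h^2$.
- **(B3)** For $q=\Psi(z)$, equation (2) becomes $\dot z_j=-i\omega_j(I)z_j$, where $I_j=|z_j|^2$. The mass is $\sum I_j$, and $\Psi$ commutes with translations and phase rotations.
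- **(B4)** The map $\varpi(I)=(\omega_j(I)-j^2)_j$ is analytic from a neighbourhood of $0$ in $\ell^2$ to $\ell^2$, with $\varpi(0)=0$ and $d\varpi(0)=-\mathrm{Id}$.

Properties (B1)–(B3) follow from [Ma, Theorems 1.1 and 1.2]; see also [KST]. Property (B4) is [Mo, Theorem 18.1 and Corollary 18.2], with the complement in [Ch, Section 2.1 and Appendix A].

Fix $\rho_0>0$ so small that all this holds, with $\|d\varpi+\mathrm{Id}\|\le1/2$, on the ball of radius $2\rho_0$ of $h^{s_0}$. Then $I_S\mapsto(\omega_j)_{j\in S}$ is a local diffeomorphism for every finite $S$. For finitely supported $z$, let $\mathcal T(z)=\{\Psi(\tilde z):|\tilde z_j|=|z_j|\text{ for all }j\}$.

The cascade uses a set $\Lambda\subset\mathbb Z^2$ of points $a=(x_a,y_a)$. It consists of the points $a_0,\dots,a_J$ and $b_1,\dots,b_J$ and, with $b_0=a_0$, of the points
$$\beta_j=\big(|b_j|^2/x_{b_j},\,0\big),\qquad b_j'=\beta_j-b_j\qquad(0\le j\le J).$$
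The $\beta_j$ are called *sources*. There are $2J+1$ *triads*, each made of a parent and two orthogonal children whose sum is the parent:
$$(\beta_j;\,b_j,b_j')\quad(0\le j\le J),\qquad (a_{j-1};\,a_j,b_j)\quad(1\le j\le J).$$
Let $c_i$ be the product of the second coordinates of the children in the $i$-th triad.

**Theorem 2.2.** *For every $\epsilon_0>0$ there is $J$ such that, for every $R\ge2$, there is a set $\Lambda$ of $4J+3$ distinct points as above with the following properties.*

- $1_\Lambda$. *Every point is nonzero and satisfies $x_a\equiv2y_a\pmod5$. Except at the sources, $y_a\not\equiv0\pmod 5$.*
- $2_\Lambda$. *For $a,a'\in\Lambda$, one has $a\cdot a'=0$ only for the two children of a triad. If $a\ne a'$, one has $(a-a')\cdot a'=0$ only when $a$ is the parent of $a'$.*
- $3_\Lambda$. *$\sum\nu_ic_i\ne0$ for all integer vectors $\nu$ with $0<|\nu|_1\le R$.*
- $4_\Lambda$.  *All points satisfy $|a|\le|\beta_0|$. The sum of $|a|^{2s}$ over $\Lambda\setminus\{\beta_0,a_0,\dots,a_{J-1}\}$ is at most $\epsilon_0|\beta_0|^{2s}$.*

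The toy model has one amplitude $X_a(\tau)$ for each $a\in\Lambda$. The $i$-th triad $(P;a,a')$ contributes
$$A_iX_aX_{a'}\ \text{ to }\dot X_P,\qquad -A_iX_P\overline{X_{a'}}\ \text{ to }\dot X_a,\qquad -A_iX_P\overline{X_a}\ \text{ to }\dot X_{a'}. \tag{3}$$
Let $X^\infty$ be the equilibrium equal to $1$ at $\beta_0$, to $4$ at the other sources, and to $0$ elsewhere.

**Theorem 2.3.** *Given $J$ and $\epsilon_0$, there are $A_i^0\ge1$ and $C$ with the following property. For all $A_i\in[A_i^0,2A_i^0]$, system (3) has a real solution on $[0,\infty)$ with*
$$|X_a|\le5,\qquad |X(\tau)-X^\infty|\le Ce^{-\tau},\qquad X_{\beta_0}(0)^2+\sum_{j<J}X_{a_j}(0)^2\le\epsilon_0 .$$

The couplings $A_i$ will come from an axial background. Let $z_j=\sqrt{I_j}\,e^{i\varphi_j}$ be supported in a finite set $S$, and let $f(\varphi)$ be the value of $\Psi(z)$ at $x=0$. For a function $F(\varphi)$, write $F_\ell$ for its Fourier coefficients, $\ell\in\mathbb Z^S$. Put $m(\ell)=\sum\ell_j$ and $h(\ell)=\sum j\ell_j$. By (B3),
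$$\Psi(z)=\sum_{m(\ell)=1}f_\ell(I)\,e^{i\ell\cdot\varphi}e^{ih(\ell)x}.$$

**Theorem 2.4.** *Let $z^0$ be finitely supported with $\|z^0\|_{h^{s_0}}<\rho_0$. Let $\delta_1>0$, and let $c_1,\dots,c_{2J+1}$ be distinct nonzero integers. There are a finite set $S\supset\operatorname{supp}z^0$, disjoint pairs $\{p_i,p_i+1\}\subset S\setminus\operatorname{supp}z^0$ (the* switches*), actions $I^*$, vectors $\ell_i\in\mathbb Z^S$ and an integer $\zeta\ge1$ such that:*

1. *$I^*$ vanishes on the switches and is positive on the rest of $S$, and $\|\sqrt{I^*}-|z^0|\|_{h^s}<\delta_1$.*
2. *$m(\ell_i)=1$ and $h(\ell_i)=0$. The restriction of $\ell_i$ to the switches is $e_{p_i}-e_{p_i+1}$.*
3. *$\omega(I^*)\cdot\ell_i=-2\zeta c_i$. As a function of the actions outside the switches, $(\omega\cdot\ell_i)_i$ is a submersion at $I^*$.*
4. *$f_{\ell_i}(I)/\sqrt{I_{p_i}I_{p_i+1}}$ has a nonzero limit as $I\to I^*$.*

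The next definition is what makes the construction iterable.

**Definition 2.5.** A *frame* is a quadruple $\mathfrak F=(z,L,\delta,\gamma)$. Here $z$ is finitely supported, $L\subset\mathbb Z^{d-1}$ has finite index, $\delta,\gamma>0$, and $\|z\|_{h^{s_0}}+2\delta<\rho_0$. An $H^s$ solution $u$ of (2) *shadows* $\mathfrak F$ on $[0,T]$ if its rows lie in $L$, if $\|u(0)-\Psi(z)\|_{H^s}\le\delta$, and if
$$\inf_{q\in\mathcal T(z)}\Big(\|u(t)-q\|_{H^{s_0}}+e^{-\gamma t}\|u(t)-q\|_{H^s}\Big)\le\delta\qquad(0\le t\le T).$$

**Theorem 2.6** (Approximation Theorem). *Given a frame $\mathfrak F$ and $K>0$, there are a frame $\mathfrak F'=(z',L',\delta',\gamma')$, an axial mode $k_*\ne0$ and constants $C',T_1$ with the following property. Let $T\ge T_1$, and let $u'$ shadow $\mathfrak F'$ on $[0,T]$. Then*
$$|k_*|^s\,|\hat u'(t,k_*)|\ge K\qquad(0\le t\le T),$$
*and there is a solution $u$ that shadows $\mathfrak F$ on $[0,T]$ and satisfies $\|u(t)-u'(t)\|_{L^2}\le C'e^{-\gamma't}$.*

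Theorems 2.2, 2.3 and 2.4 are proved in Sections 4, 5 and 6. Section 7 builds a normal form, and Section 8 uses it to prove Theorem 2.6.

*Proof of Theorem 1.5.* Start with $\mathfrak F_0=(0,\mathbb Z^{d-1},\delta_0,1)$, where $\delta_0\le\mu$ is small. Apply Theorem 2.6 to $\mathfrak F_{n-1}$ with $K=n+1$. This gives $\mathfrak F_n=(z^n,L_n,\delta_n,\gamma_n)$, a mode $k^n$ and a constant $C_n$. Choose $t_n$ so that
$$\sum_{i\le n}C_ie^{-\gamma_it}\le|k^n|^{-s}\qquad(t\ge t_n).$$

Fix $m$ and a sufficiently large $T^m\ge m$. The axial solution $u_{m,m}$ with datum $\Psi(z^m)$ shadows $\mathfrak F_m$. Theorem 2.6 then gives successively $u_{m,m-1},\dots,u_{m,0}$, where $u_{m,n}$ shadows $\mathfrak F_n$ on $[0,T^m]$. Comparing $u_{m,0}$ with $u_{m,n}$, we get
$$|k^n|^s\,|\hat u_{m,0}(t,k^n)|\ge n\qquad(1\le n\le m,\ \ t_n\le t\le T^m).$$

Since $u_{m,0}$ shadows $\mathfrak F_0$, its datum has $H^s$ norm at most $\mu$, and its $H^{s_0}$ norm stays at most $\mu$. A subsequence of the data converges in $H^{s_0}$ to some $u_0$ with $\|u_0\|_{H^s}\le\mu$. By the local theory in the algebra $H^{s_0}$, the solutions converge on bounded time intervals to the solution $u$ with datum $u_0$, and $H^s$ regularity persists. The lower bounds pass to the limit. Hence $\|u(t)\|_{H^s}\ge n$ for $t\ge t_n$. ∎

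## 3. Admissible lattices: proof of Theorem 2.1

By a diagonal argument, it suffices to fix $L$, $\zeta$ and a small $\delta>0$, and to find arbitrarily large $v\in L$, with $N\equiv1\pmod5$, such that
$$|G(v)-N^2/25-\zeta|<\delta,\qquad \operatorname{dist}(\vartheta\cdot v-2/5,\mathbb Z)<\delta/|v|. \tag{4}$$
For $d=2$, the set of $(\vartheta,G)$ for which (4) has a solution beyond a given size is open and dense. This proves the second claim.

For $d=3$, a change of basis reduces us to $L=\mathbb Z^2$. Fix the mixed coefficient of $G$. Let its two diagonal coefficients range over a square $Q$ of side $l$, inside a fixed compact set of positive forms. Let $\mathcal V_X$ be the set of primitive $v$ with $X\le v_1<2X$ and $v_1\le v_2\le2v_1$. It has $\asymp X^2$ pairwise nonparallel elements. Let $E_v\subset Q$ be the set where the first inequality in (4) holds for some $N$.

The allowed values of $G(v)$ form intervals of length $2\delta$, spaced $\asymp X$ apart. Hence $|E_v|\asymp l^2\delta/X$ for large $X$.

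Let $v\ne v'$ and $j=|v\wedge v'|$. The linear map $G\mapsto(G(v),G(v'))$ has Jacobian $\asymp X^2j$. On $Q$, the value $G(v)$ ranges over an interval of length $O(lX^2)$. Once it is fixed, $G(v')$ ranges over an interval of length $O(lj)$. Therefore
$$|E_v\cap E_{v'}|\lesssim\frac{lX\delta\cdot\delta(1+lj/X)}{X^2j}=\delta^2\Big(\frac l{Xj}+\frac{l^2}{X^2}\Big).$$
Given $v$ and $j$, there are $O(1)$ vectors $v'$. So, for large $X$, the function $Z_X=\sum_{v\in\mathcal V_X}\mathbf 1_{E_v}$ satisfies
$$\int_QZ_X\gtrsim l^2\delta X,\qquad\int_QZ_X^2\lesssim l^2\delta^2X^2 .$$
By the Paley–Zygmund inequality, $Z_X\ge c\delta X$ on a subset of $Q$ of measure at least $cl^2$, with $c$ independent of $Q$. By Lebesgue's density theorem, almost every $G$ satisfies $Z_X\ge c\delta X$ for infinitely many dyadic $X$.

Fix such a $G$. Then $\sum1/|v|$ diverges over pairwise nonparallel solutions of the first inequality. The second inequality defines events in $\vartheta\in\mathbb R^2/\mathbb Z^2$. They have probability $2\delta/|v|$ and are pairwise independent. By the Borel–Cantelli lemma for such events, infinitely many of them occur almost surely. ∎

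## 4. Construction of the set $\Lambda$: proof of Theorem 2.2

We use rational points with denominators prime to $5$, and clear denominators at the end. Choose $a_0$ with $x\equiv2y\not\equiv0\pmod5$. With $(x,y)^\perp=(-y,x)$, set
$$a_j=\frac{a_{j-1}+t_j\,a_{j-1}^\perp}{1+t_j^2},\qquad b_j=a_{j-1}-a_j,\qquad t_j\equiv1\pmod5 .$$
The allowed $t_j$ are dense in $\mathbb R$, and $a_j\perp b_j$.

**Property $1_\Lambda$.** Modulo $5$ we have $a_{j-1}^\perp\equiv2a_{j-1}$. Hence $a_j\equiv4a_{j-1}$ and $b_j\equiv2a_{j-1}$. Also $|b_j|^2\equiv0$, so $\beta_j\equiv0$ and $b_j'\equiv-b_j$.

**Property $4_\Lambda$.** Let $a_0$ make a small angle $\psi_0$ with the axis. Then $|b_0'|\le\psi_0|\beta_0|$. Take $\arctan t_j$ close to $(-1)^j\psi$, where $\psi\ll\psi_0$, so that all $a_j$ have angles in $[\psi_0/2,2\psi_0]$. For $j\ge1$,
$$|a_j|\le e^{-j\psi^2/4}|a_0|,\qquad |b_j|,|b_j'|\le|\beta_j|\lesssim\frac{\psi}{\psi_0}|a_{j-1}| .$$
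The sum in $4_\Lambda$ is therefore
$$\lesssim\big(\psi_0^{2s}+\psi_0^{-2s}\psi^{2s-2}+e^{-sJ\psi^2/2}\big)|\beta_0|^{2s}.$$
Since $s>1$, it suffices to choose $\psi_0$, then $\psi$, then $J$. These choices leave each $t_j$ free in an interval, and they do not involve $R$.

**Properties $2_\Lambda$ and $3_\Lambda$.** Both are clear for the first triad. We choose the $t_j$ one at a time. It is enough to see that no forbidden relation holds identically in $t_j$. Let $a$ be an old point, and let $a'$ be one of the new points $a_j,b_j,b_j',\beta_j$.

- The product $a\cdot a'$ is not identically zero. Indeed $a_j,b_j,b_j'$ rotate with $t_j$, and $x_a\ne0$.
- The relation $(a'-a)\cdot a=0$ is not an identity, since $a'$ tends to $0$ as $t_j\to0$ or as $t_j\to\infty$.
- The relation $(a-a')\cdot a'=0$ puts $a'$ on the circle with diameter $[0,a]$. The points $a_j,b_j$ sweep the circle with diameter $[0,a_{j-1}]$, while $\beta_j,b_j'$ are unbounded. So this is an identity only for the intended triad.

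Among the new points, $a_j\parallel b_j'\perp b_j$, and $\beta_j=b_j+b_j'$ is orthogonal to none of them. For small $t_j\neq0$, the point $a_j$ is much larger than the other three. These facts leave only the intended relations. They also show that the points are distinct.

Finally, with $y=y_{b_j}$, the two new numbers $c_i$ are $(y_{a_{j-1}}-y)y$ and $-y^2$. No nontrivial combination of them is constant in $t_j$. This gives $3_\Lambda$. ∎

## 5. The toy model: proof of Theorem 2.3

We reverse time, which changes the signs in (3), and add the triads inductively. We construct a solution for $\tau\le0$ that tends to the equilibrium like $e^\tau$ and has $X_{a_j}(0)$ as close to $1$ as we wish.

All solutions used below satisfy the conserved relations
$$X_{\beta_0}^2+\sum_iX_{a_i}^2=1,\qquad X_{\beta_j}^2+X_{b_j'}^2=(X^\infty_{\beta_j})^2,\qquad X_{b_j}^2=X_{b_j'}^2+\sum_{i\ge j}X_{a_i}^2\quad(j\ge1).$$
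They give $|X_a|\le5$, and they reduce the last claim of the theorem to $X_{a_J}(0)\approx1$.

For $j=0$ and $A\in[1,2]$, take $X_{\beta_0}=-\tanh A\tau$ and $X_{a_0}=X_{b_0'}=\operatorname{sech}A\tau$.

For the inductive step, write $n,m,k,\tilde k,\beta$ for the amplitudes of $a_{j-1},a_j,b_j,b_j',\beta_j$. Let the two new couplings be $A$ and $\lambda A$, with $A$ large and $\lambda\in[1/2,2]$. Then
$$\dot n=(\text{old terms})-\lambda Amk,\quad \dot m=\lambda Ank,\quad \dot k=A(\beta\tilde k+\lambda nm),\quad \dot{\tilde k}=A\beta k,\quad\dot\beta=-Ak\tilde k .$$
Start at a time $\tau_0<0$ on the old solution, with $m=0$, $k=\tilde k=\varsigma\in(0,1]$ and $\beta=\sqrt{16-\varsigma^2}$.

While $\tilde k\le1$, we have $\beta\in[\sqrt{15},4]$ and $|\lambda n|\le2$. The cone
$$\tilde k/2\le k\le2\tilde k,\qquad |m|\le\tilde k$$
is then invariant, and in it $\dot{\tilde k}\ge\frac32A\tilde k$. The time needed to reach $\tilde k=1$ is continuous in $\varsigma$ and takes every nonnegative value. Choose $\varsigma$ so that $\tilde k(0)=1$.

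For $\tau\le0$ we then have $|m|,k,\tilde k\le2e^{3A\tau/2}$. The old system is forced only through $n$, by a term $O(Ae^{3A\tau})$. If $A$ is large compared with its Lipschitz constant, the old variables move by $O(e^{3A\tau})$. Let $\tau_0\to-\infty$ along a subsequence. We obtain a solution with the required decay.

Now use the time $A\tau$ and let $A\to\infty$. Every limit solves the five equations above with $A=1$ and without the old terms. It emanates from $(n,m,k,\tilde k,\beta)=(\alpha,0,0,0,4)$, where $\alpha\approx1$ is the old value of $n(0)$. With $\psi=\int_{-\infty}^\tau k$, it satisfies
$$\beta+i\tilde k=4e^{i\psi},\qquad n+im=\alpha e^{i\lambda\psi},\qquad \dot\psi^2=16\sin^2\psi+\alpha^2\sin^2\lambda\psi .$$
Thus $\psi$ reaches $\pi/(2\lambda)$ in bounded time, and at that moment $m=\alpha$. For large $A$, the true solution therefore has $m\approx\alpha$ at a time $O(1/A)$, which we take as the new origin. By compactness, all estimates are uniform in $\lambda$ and in the earlier couplings. ∎

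## 6. The background: proof of Theorem 2.4

Let $z$ be supported in $S$, let $p\notin S$, and fix an integer $j\ne0$. Denote by $\mathsf A_p,\mathsf B_p,\mathsf C_p$ the values at $x=0$ of
$$\partial_{z_p}\Psi,\qquad\partial_{\bar z_p}\Psi,\qquad\partial_{z_p}\partial_{\bar z_{p+j}}\Psi,$$
regarded as functions of $\varphi$.

**Lemma 6.1.** *As $|p|\to\infty$, locally uniformly in $z$,*
$$\varpi_p=O(1/|p|),\qquad p^2\mathsf B_p\to-f^2/2,\qquad jp\,\mathsf C_p\to-f .$$
*The first estimate also holds for the derivatives in $I_S$.*

*Proof.* Use the norm $\sum e^{\sigma|\ell|}|F_\ell|$ with $\sigma>0$ small. By (B1), (B2) and Cauchy's estimates,
$$\mathsf A_p=1+O(1/|p|),\qquad\mathsf B_p=O(1/|p|),\qquad\mathsf C_p=O(1),$$
also for complex $z$. Put $V=2|f|^2-2\sum I_i$, so that $V_0=0$. Differentiating the axial equation gives
$$\begin{aligned}
(\omega\cdot\ell+\omega_p-(h(\ell)+p)^2)\,\mathsf A_{p,\ell}&=(V\mathsf A_p+f^2\bar{\mathsf B}_p)_\ell,\\
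(\omega\cdot\ell-\omega_p-(h(\ell)-p)^2)\,\mathsf B_{p,\ell}&=(V\mathsf B_p+f^2\bar{\mathsf A}_p)_\ell,\\
(\omega\cdot\ell+\omega_p-\omega_{p+j}-(h(\ell)-j)^2)\,\mathsf C_{p,\ell}&=\big(2f+V\mathsf C_p+f^2\bar{\mathsf C}'_p+O(1/|p|)\big)_\ell .
\end{aligned}$$
Here $\mathsf C_p'$ is $\mathsf C_p$ with $p$ and $p+j$ exchanged.

The first identity at $\ell=0$ bounds $\varpi_p$, and Cauchy's estimates bound its derivatives. Harmonics with $|\ell|>|p|^{1/4}$ are negligible. For the others, the factors on the left of the last two identities are $-2p^2(1+o(1))$ and $-2jp(1+o(1))$. This gives the limit for $\mathsf B_p$. It also gives $\mathsf C_p,\mathsf C_p'=O(1/|p|)$, and then the last limit. ∎

Call $\ell$ *good* at $I$ if
$$m(\ell)\ge1,\qquad (f^{m(\ell)})_\ell\ne0,\qquad \varpi(I)\cdot\ell\in2\mathbb Z .$$
All changes of the actions below can be made as small as we wish in the sense of item 1.

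**Step 1: independent good vectors.** Enlarge the support of $z^0$ to a set $S$ with at least $2J+1$ elements. By (B4), we may perturb the actions so that they are positive on $S$ and $\varpi_S$ is rational. Let $\mathcal G$ be the finite subgroup of $\mathbb T^S$ generated by $\pi\varpi_S$. The good vectors are exactly the harmonics of the functions
$$\sum_{\theta\in\mathcal G}f(\varphi+\theta)^m,\qquad m\ge1 .$$

Suppose that they are all orthogonal to a direction $e\neq0$. Then these power sums are constant along $e$, and so is the multiset $\{f(\varphi+\theta)\}_{\theta\in\mathcal G}$. By continuity, $f$ is constant along $e$. By translation invariance, so is $\Psi(z)$, which contradicts injectivity. Hence there are $2J+1$ linearly independent good vectors.

**Step 2: reduction to $m(\ell)=h(\ell)=1$.** Let $\ell$ be one of these vectors, with $m=m(\ell)\ge2$. Add a far mode $p$ with small action. By Lemma 6.1,
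$$(f^{m-1})_{\ell-e_p}=\sqrt{I_p}\,\Big(-\frac{m-1}{2p^2}\big((f^m)_\ell+o(1)\big)+O(I_p)\Big).$$
This is nonzero if $p$ is large and $I_p>0$ is then small.

Replacing $\ell$ by $\ell-e_p$ changes the function $\varpi\cdot\ell$ of the old actions by $o(1)$ in $C^1$. By (B4) and linear independence, a small change of the old actions restores all the conditions $\varpi\cdot\ell\in2\mathbb Z$. The nonzero coefficients stay nonzero. We have thus lowered $m(\ell)$ by one, and we repeat until $m(\ell)=1$.

If now $j=h(\ell)-1\ne0$, replace $\ell$ by $\ell+e_p-e_{p+j}$. The same argument applies, using the limit for $\mathsf C_p$. We end with independent good vectors $\tilde\ell_i$ satisfying $m(\tilde\ell_i)=h(\tilde\ell_i)=1$.

**Step 3: the switches.** Since $j^2\equiv j\pmod2$, the number $o_i=\omega\cdot\tilde\ell_i$ is an odd integer. For a large integer $\zeta$, put
$$p_i=\zeta c_i+\frac{o_i-1}2,\qquad \ell_i=\tilde\ell_i+e_{p_i}-e_{p_i+1},$$
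and give the new modes zero action. The pairs are disjoint, and item 2 holds. By Lemma 6.1,
$$\omega\cdot\ell_i=\omega\cdot\tilde\ell_i-o_i-2\zeta c_i+O(1/\zeta)$$
in $C^1$. A last adjustment of the old actions gives item 3. The limit for $\mathsf C_p$ gives item 4. ∎

## 7. The normal form

### 7.1. Choice of the parameters

Let $\mathfrak F=(z^0,L,\delta,\gamma_0)$ and $K$ be as in Theorem 2.6. We choose the following, in this order.

1. A number $\epsilon_0$, small in terms of $\delta/K$. Then $J$ and the toy model.
2. An exponent $\kappa>0$, small in terms of $s$, $s_0$ and the toy model. Then $\Lambda$, with $R=(2s+6)/\kappa+2$.
3. The background of Theorem 2.4, with $\delta_1$ small in terms of $\delta$ and $z^0$.
4. A pair $(v,N)$ far along the sequence of Definition 1.4 for $L$ and $\zeta$.

The symbols $O$, $o$ and $\lesssim$ refer to $N\to\infty$, with constants depending on choices 1–3. We write $X\preceq Y$ if $X\le N^{C\kappa}Y$ for large $N$, where $C$ depends only on $s$ and the toy model.

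If $d=2$, let $L'=\mathbb Zv$. If $d=3$, let $L'\subset L$ be generated by $v$ and one vector at distance at least $N^2$ from $\mathbb Rv$. From now on all rows lie in $L'$. In particular $G(n)\gtrsim N^2$ for $n\ne0$.

Write $\vartheta\cdot v\in\frac25+\varrho_N+\mathbb Z$, with $\varrho_N=o(1/N)$. By $1_\Lambda$, the points
$$k(a)=\Big(\frac{Nx_a}5+\varrho_Ny_a,\ y_av\Big),\qquad a\in\Lambda,$$
belong to $\Gamma$. We call them *active*, and we keep the words source and triad for them. They depend additively on $a$, and
$$k(a)\cdot k(a')=\frac{N^2}{25}\,a\cdot a'+\zeta y_ay_{a'}+o(1). \tag{5}$$
So the $i$-th triad $(P;k,k')$ has detuning
$$D_i=|k|^2+|k'|^2-|P|^2=-2\zeta c_i+o(1).$$
Set
$$k_*=k(\beta_0),\qquad\varepsilon=4K|k_*|^{-s},\qquad g=N^{-\kappa},\qquad\gamma=g\varepsilon .$$

We consider actions $I^\infty$ with three properties: $I^\infty_S$ is near $I^*$, the switch actions are of order $g$, and the sources have actions $(\varepsilon X^\infty_a)^2$. All other actions vanish. Put $\omega=(\omega_j(I^\infty))_{j\in S}$. Let $q_0(\varphi)=\Psi(z_S)$, where $z_S$ is supported in $S$ with actions $I_S^\infty$.

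For small fixed $\sigma,c>0$, define
$$\mathbf w(\ell)=e^{\sigma|\ell|}(c\,g^{-1/2})^{|\ell|_{\rm sw}},\qquad\mathcal L=\{\ell:\mathbf w(\ell)\le N^{2s+6}\},$$
where $|\ell|_{\rm sw}$ is the $\ell^1$ norm of the switch components. On $\mathcal L$ we have $|\ell|\lesssim\log N$.

Let $\mathfrak A$ be the Banach algebra of real-linear operators
$$\sum_\ell e^{i\ell\cdot\varphi}(U^+_\ell+U^-_\ell\mathcal C).$$
Here $\mathcal C$ is complex conjugation, and $U_\ell^\pm$ is a Fourier multiplier composed with the axial shift by $h(\ell)$. The norm is $\sum\mathbf w(\ell)\|U^\pm_\ell\|$.

By (B1), (B2) and Cauchy's estimates, multiplication by $q_0$ and the operators $d\Psi(z_S)$, $d\Phi(q_0)$ are bounded in $\mathfrak A$. In the last two, the row and column of index $j$ differ from those of the identity by $O(1/\langle j\rangle)$. Harmonics outside $\mathcal L$ contribute $O(N^{-s-3})$ in all the norms used below.

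We measure errors in the weighted $\ell^2$ norm $\|\cdot\|_t$ with weight
$$\langle k\rangle_*^{s_0}+e^{-\gamma t/10}\langle k\rangle_*^s,\qquad\langle k\rangle_*=\max\Big(1,\frac{g^2|k_1|}N,\frac{g^2G(n)^{1/2}}N\Big).$$
Since $L'$ is sparse and $s_0>d/2$, the Cauchy–Schwarz inequality gives
$$\|\cdot\|_{\ell^1}\preceq N^{1/2}\|\cdot\|_t. \tag{6}$$
The norm $\|\cdot\|_t+\|\cdot\|_{\ell^1}$ is an algebra norm, uniformly in $N$ and $t$. By (B1), $\Psi$ and $\Phi$ have uniformly bounded derivatives in this norm, near $z_S$ and $q_0$ respectively.

An axial mode $j$ is *low* if $|j|\le N^{1/4}$. Let $\mathcal K$ be the set of transverse modes with $|k_1|\ge c_0N$ and $|k|\le C_0N$. The next lemma fixes $c_0$ and $C_0$. It is the reason for the congruence in $1_\Lambda$.

**Lemma 7.1.** *For suitable $c_0$ and $C_0$, the set $\mathcal K$ contains the transverse active modes and has the following property. Let $P$ be active, and let $k+k'=P+h$ with $h$ an axial mode of size $O(\log N)$. Assume that $k,k'$ are neither low nor both axial, and that $|(k-h)\cdot(k'-h)|\le N^{1/2}$. Then $k,k'\in\mathcal K$.*

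*Proof.* The modes $k-h$ and $k'-h$ lie near the sphere with diameter $[0,P]$, so they are $O(N)$. Suppose $k$ is axial. Then $k'$ lies in the row $yv$ of $P$, with $y\not\equiv0\pmod5$. Hence $|k_1'-h|\ge1/6$. The numbers $k_1-h$ and $k_1'-h$ are bounded away from zero and have sum $\asymp N$. Their product is therefore $\gtrsim N$, a contradiction.

So both modes are transverse, and their rows are nonzero multiples of $v$. This forces $|(k_1-h)(k_1'-h)|\gtrsim N^2$, and so $|k_1|,|k_1'|\gtrsim N$. ∎

### 7.2. The linear part and the tuning

Write $u=q+w$, with $q=\Pi_0u$ axial and $w=\Pi_\perp u$ transverse. Put $V_q=2|q|^2-2\langle|q|^2\rangle$. Then (2) reads
$$\begin{aligned}
i\dot q&=-\Delta q+(|q|^2-2\langle|q|^2\rangle)q+2q\big(\Pi_0|w|^2-\langle|w|^2\rangle\big)+\bar q\,\Pi_0w^2+\Pi_0(|w|^2w),\\
i\dot w&=-\Delta w+V_qw+q^2\bar w+\Pi_\perp\big(2q|w|^2+\bar qw^2+|w|^2w\big)-2\langle|w|^2\rangle w .
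\end{aligned}\tag{7}$$

**Lemma 7.2.** *There is $T_0(\varphi)=\mathrm{Id}+O(1/N)$ in $\mathfrak A$, continuous in $I_S^\infty$, such that $w=T_0\xi$ transforms*
$$i\dot w=-\Delta w+V_{q_0}w+q_0^2\bar w,\qquad\dot\varphi=-\omega,$$
*into $i\dot\xi=(-\Delta+H(\varphi))\xi+O(N^{-s-3})\xi$. The operator $H$ is Hermitian, is bounded in $\mathfrak A$, preserves rows, and has harmonics only in $\mathcal L$. On each mode with $|k_1|\ge c_0N$ it acts as multiplication by a real function $d_k(\varphi)=O(1/N)$.*

*Proof.* Among the harmonics $\ell\in\mathcal L$, we remove two kinds of entries.

- Antilinear entries. Their divisors $|k|^2+|k'|^2\pm\omega\cdot\ell$ are $\gtrsim N^2$.
- Linear entries from $k$ to $k'\ne k$ with $\max(|k_1|,|k_1'|)\ge c_0N$. Their divisors $k_1^2-k_1'^2\pm\omega\cdot\ell$ have modulus $\gtrsim N$.

Conjugate by the exponential of the Hamiltonian operator whose entries are these entries divided by their divisors. The unwanted part gains a factor $O(1/N)$ in $\mathfrak A$, and the system remains Hamiltonian. Repeat $\lceil s\rceil+3$ times, setting aside the harmonics outside $\mathcal L$. Finally, $d_k=O(1/N)$ because $V_{q_0}$ has zero spatial mean. ∎

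For $k\in\mathcal K$, let $\Omega_k$ be $|k|^2$ plus the average of $d_k$. For a source $k$, let $\Omega_k=\omega_k(I^\infty)$. In both cases $\Omega_k=|k|^2+O(1/N)$; for sources this follows from Lemma 6.1 and (B4).

Let $\mathcal D$ consist of $0$ and of those numbers $|k|^2+|k'|^2-|P|^2$ that are $O(\log N)$, where $P$ is active, $k,k'\in\mathcal K$, and $k+k'=P+h(\ell)$ for some $\ell\in\mathcal L$. The implied constant is taken large enough to cover $|\omega\cdot\ell|+1$ on $\mathcal L$. Only boundedly many rows occur, so $\#\mathcal D\le(\log N)^{O(1)}$.

**Lemma 7.3.** *One can choose $I_S^\infty=I^*+o(1)$ so that:*

- *(a) $\Omega_k+\Omega_{k'}-\Omega_P=\omega\cdot\ell_i$ for the $i$-th triad $(P;k,k')$;*
- *(b) $A_i:=2|f_{\ell_i}|/g$ lies in $[A_i^0,2A_i^0]$;*
- *(c) $|\omega\cdot\ell-D|\ge g^2$ for all $D\in\mathcal D$ and all $\ell\in\mathcal L$ outside the span of the $\ell_i$.*

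*Proof.* By item 4 of Theorem 2.4, we can choose switch actions of order $g$ for which $A_i$ is close to $\frac32A_i^0$. By item 3, we can then solve $\omega\cdot\ell_i=D_i$ for the other actions.

Use $\omega$ as the coordinate. Property (b) persists on a ball of radius $\asymp g$ in the affine space $\{\omega\cdot\ell_i=D_i\text{ for all }i\}$. For integer $\ell$ outside the span, the gradient of $\omega\cdot\ell$ along this space is bounded below. So the inequalities $|\omega\cdot\ell-D|<2g^2$ exclude a proportion at most $g(\log N)^{O(1)}$ of the ball. Pick a remaining point $\omega^\flat$ in the concentric ball of half the radius.

Let $\ell_i^\vee$ satisfy $\ell_j\cdot\ell_i^\vee=\delta_{ij}$, and set $\omega=\omega^\flat+\sum t_i\ell_i^\vee$. Then (a) is a fixed point equation for $(t_i)$, with a continuous right-hand side of size $O(1/N)$. Brouwer's theorem solves it. This correction preserves (b) and (c). ∎

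Let $\ell\in\mathcal L$ lie in the span. Its switch components show that $\ell=\sum\nu_i\ell_i$, with $\nu$ an integer vector and $|\nu|_1\le R-1$. Moreover,
$$f_\ell=O(g^{|\nu|_1}),\qquad\omega\cdot\ell=-2\zeta\sum\nu_ic_i+o(1). \tag{8}$$
By (c), (8) and $3_\Lambda$, we have
$$|\omega\cdot\ell|\ge g^2\quad(\ell\in\mathcal L,\ \ell\ne0),\qquad|\omega\cdot\ell-D_i|\ge g^2\quad(\ell\in\mathcal L,\ \ell\ne\ell_i). \tag{9}$$
By the first bound, a phase rotation of size $O(g^{-2}/N)$ replaces $|k|^2+d_k$ by the constant $\Omega_k$ for each $k\in\mathcal K$. Call the resulting transformation $T(\varphi)$. It satisfies $T-\mathrm{Id}\preceq1/N$.

### 7.3. The quadratic terms

Write $q=\Psi(z)$ and $w=T(\varphi)\xi_\perp$. Our variables are the angles $\varphi$ of $z_S$ and
$$\eta=(Y,\xi),\qquad Y=g^{-3}(I_S-I_S^\infty),\qquad\xi=(z_{\mathbb Z\setminus S},\xi_\perp).$$
The variable $Y$ has weight one and counts as low. The components of $\eta$ that are not active are *passive*; we denote them by $\eta_{\rm p}$.

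Take a point $\eta^0$ of the axial torus with actions $I^\infty$, and write $\eta=\eta^0+\Delta$. We work in the region
$$|\Delta_{\rm act}|\lesssim\varepsilon,\qquad|\xi_k|\le6\varepsilon\ \ (k\text{ active}),\qquad\|\Delta_{\rm p}\|_t\le N^{-2/3}\varepsilon. \tag{10}$$
Two modes $k,k'\in\mathcal K$ form a *pair of type $i$ for $P$* if $P$ is active, $k+k'=P$, and
$$\big||k|^2+|k'|^2-|P|^2-\omega\cdot\ell_i\big|<g^2 .$$
A *source pair* is a pair for which $P$ is a source.

**Theorem 7.4.** *There is a change of variables $\eta\mapsto\eta+B(\varphi)(\eta,\eta)$ that fixes axial states, satisfies $\|B\|_t\preceq\varepsilon\|\Delta\|_t$ in (10), and brings (2) to the form*
$$\begin{aligned}
\dot\varphi&=-\omega+\mathcal R_\varphi,\\
i\dot\xi_k&=\Omega_k\xi_k+\mathcal Q_k+\mathcal R_k\qquad(k\text{ active}),\\
i\dot\eta_{\rm p}&=(D(\varphi)+\mathcal H)\eta_{\rm p}+\mathcal S\bar\eta_{\rm p}+\mathcal R_{\rm p}.
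\end{aligned}$$
*The terms have the following properties.*

1. *The $i$-th triad $(P;k,k')$ contributes $2\overline{f_{\ell_i}e^{i\ell_i\cdot\varphi}}\,\xi_k\xi_{k'}$ to $\mathcal Q_P$. It contributes $2f_{\ell_i}e^{i\ell_i\cdot\varphi}\xi_P\bar\xi_{k'}$ to $\mathcal Q_k$, and symmetrically to $\mathcal Q_{k'}$.*
2. *$D$ is Hermitian, commutes with the weight, and equals $\Omega_k$ on $\mathcal K$.*
3. *$\mathcal H$ is Hermitian and real-linear in the active amplitudes. It is a sum of shifts by $O(N)$ with bounded total coefficient. Its part carrying a source amplitude has no entry involving a mode of a source pair.*
4. *Up to $O(g^3\varepsilon)$, $\mathcal S$ consists of the terms $2f_{\ell_i}e^{i\ell_i\cdot\varphi}\xi_P\bar\xi_{k'}$ in the equation for $\xi_k$, for passive pairs $k,k'$ of type $i$ for $P$.*
5. *In (10), the remainder $\mathcal R=((\mathcal R_k)_k,\mathcal R_{\rm p})$ and $\mathcal R_\varphi$ satisfy*
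$$\|\mathcal R\|_t\preceq N^{-1}\varepsilon|\Delta_{\rm act}|+N^{-1/6}\varepsilon\|\Delta_{\rm p}\|_t,\qquad|\mathcal R_\varphi|\lesssim g^3|Y|+N^{C\kappa}\varepsilon\|\Delta\|_t .$$

*Proof.* **Step 1: expansion.** By (B3), the purely axial terms of (7) only rotate the $z_j$. This gives the equation for $\varphi$. Expand the other equations in powers of $\eta$. Their linear part is that of Section 7.2. Every nonlinear term has a transverse factor, except the frequency shifts $(\omega_j(I)-\omega_j(I^\infty))\xi_j$. Recall that $\varepsilon\lesssim1/N$. The following terms obey the bound on $\mathcal R$.

- Cubic terms. By (6) they are $\preceq\varepsilon^2(|\Delta_{\rm act}|+N^{1/2}\|\Delta_{\rm p}\|_t)$.
- Products of two passive variables, by (6) and (10).
- The error in Lemma 7.2, the harmonics outside $\mathcal L$, and the term $\partial_\varphi T\,(\dot\varphi+\omega)\xi_\perp$.
- The frequency shifts, by (B4). For a source, the coefficient of $Y$ is $O(1/N)$ by Lemma 6.1.
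- The errors made by replacing $T$ with the identity, and $d\Psi,d\Phi$ with the identity on modes that are not low. Their relative size is $\preceq N^{-1/4}$. It is $\preceq N^{-1}$ when both factors are active, since all non-low modes involved then have size $\gtrsim N$.

What remains are quadratic monomials with an active factor and a harmonic $\ell\in\mathcal L$. Each involves three modes, namely two factors and an output, not all axial.

**Step 2: elimination.** Let $\mathfrak d$ be the divisor of a monomial, computed with $\omega$ and the frequencies $|k|^2$. We remove the monomial by adding its quotient by $\mathfrak d$ to the output variable. We do so in two cases:

- (I) $|\mathfrak d|\ge N^{1/2}$;
- (II) $|\mathfrak d|\ge g^2$, and each of the three modes is a source or lies in $\mathcal K$.

This defines $B$. It is a sum of weighted shifts multiplied by active amplitudes, so it satisfies the stated bound.

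The true linear part differs from $|k|^2$ by a bounded operator, and by $O(1/N)$ on the modes in case (II). The relative error is therefore $\preceq1/|\mathfrak d|$ in case (I), and $\preceq1/N$ in case (II). We shall see that $|\mathfrak d|\gtrsim N$ in case (I) whenever both factors are active. So these errors, and the new cubic terms, belong to $\mathcal R$.

**Step 3: monomials with a low variable.** The other two modes are an active transverse mode $k$ and a mode $k'$ that differs from $\pm k$ by an axial integer of size $O(N^{1/4})$. Hence $|\mathfrak d|\gtrsim N$, unless $k'=k$ and the two frequencies cancel. That last monomial is absent from (7), because spatial means have been subtracted from $\Pi_0|w|^2$ and from $V_q$. So all these terms are removed.

**Step 4: the other monomials.** They derive from Hamiltonian terms
$$\overline{f_\ell e^{i\ell\cdot\varphi}}\,\xi_k\xi_{k'}\bar\xi_P+\text{c.c.},\qquad P=k+k'-h,\quad h=h(\ell).$$
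Their divisor is
$$\mathfrak d=|k|^2+|k'|^2-|P|^2-\omega\cdot\ell=-2(k-h)\cdot(k'-h)+O(\log^2N).$$

*At least two of $k,k',P$ are active.* By (5) and $2_\Lambda$, we have $|\mathfrak d|\gtrsim N^2$ unless two active modes occupy their positions in a triad. In that case, $h\ne0$ displaces the third mode and gives $|\mathfrak d|\gtrsim N$. If $h=0$, then by (9) only $\ell=\ell_i$ survives. This yields $\mathcal Q$.

*Only $P$ is active.* By Lemma 7.1, a surviving term has $k,k'\in\mathcal K$, and so $|\mathfrak d|<g^2$. By Lemma 7.3(c), $\ell=\sum\nu_i\ell_i$. Since $m(\ell)=1$, either $\ell$ is one of the $\ell_i$ or $|\nu|_1\ge3$. With (8), this yields $\mathcal S$.

*Only one of $k,k'$ is active.* These terms survive in conjugate pairs and form $\mathcal H$.

It remains to prove the last claim in item 3. Let the active mode be a source $\beta'$, and let $k$ be the other child. Then
$$\mathfrak d=-2(\beta'-h)(k_1-h)+O(\log^2N).$$
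A surviving term thus has $|k_1-h|\lesssim N^{-1/2}$, and so $k\notin\mathcal K$.

Suppose that $P$ belongs to a pair of type $i$ for a source $\beta$, and let $nv$ be its row. Since $k_1-h\in\mathbb Z+2n/5+o(1/N)$, we get $5\mid n$ and $P_1=\beta'+o(1/N)$. The pair condition becomes
$$-2\big(\beta'(\beta-\beta')-n^2G(v)\big)=-2\zeta c_i+o(1).$$
The left side is $2\zeta n^2+o(1)$ plus an integer multiple of $2N^2/25$. Hence $n^2=-c_i$. This is impossible, because $5\nmid c_i$ by $1_\Lambda$. ∎

## 8. Proof of Approximation Theorem 2.6

**The new frame.** Let $z'$ have actions $I^\infty$, the phases of $z^0$ on $\operatorname{supp}z^0$, and positive entries at the sources. Choose the phases of the switches so that
$$2f_{\ell_i}e^{i\ell_i\cdot\varphi(0)}=-igA_i .$$
Set $\gamma'=\gamma/10$. The number $\delta'$ is chosen after $N$, as small as needed. Constants in $O_N(\delta')$ may depend on $N$, but not on $t$ or $T$. The sources are $o(1)$ in $h^{s_0}$, so $\mathfrak F'=(z',L',\delta',\gamma')$ is a frame.

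Expanding $\Psi$ at $z_S$ gives $|\hat q(k_*)|=\varepsilon(1+o(1))$ for every $q\in\mathcal T(z')$. This proves the first assertion for small $\delta'$.

**The error.** Let $Z'(t)$ denote the coordinates of $u'(t)$ given by Theorem 7.4. Let $Z^0(t)$ be the point of $\mathcal T(z')$ with the same angles on $S$ and at the sources. Then $\|Z'-Z^0\|_t=O_N(\delta')$. The angles of $Z^0$ start within $O_N(\delta')$ of those of $z'$, and they turn at the velocities $-\omega$ and $-\Omega_k$, up to $O_N(\delta')$.

Apart from the constant diagonal term $-i|k|^2$, the vector field $\mathcal X$ is $C^2$ in $\|\cdot\|_t$, uniformly in $t$. So, for another solution $Z=Z'+\tilde\Delta$,
$$\dot{\tilde\Delta}=\mathcal X(Z^0+\tilde\Delta)-\mathcal X(Z^0)+O_N(\delta')\|\tilde\Delta\|_t .$$
Write $\tilde\Delta=(\Delta_\varphi,\Delta)$. Theorem 7.4 applies to the point $Z^0+\tilde\Delta$.

Let $X$ be the orbit of Theorem 2.3 for the couplings $A_i$. By Lemma 7.3(a) and the choice of phases, the functions $\xi_{k(a)}=\varepsilon X_a(\gamma t)e^{-i\Omega_{k(a)}t}$ solve the active equations without remainders. Define
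$$M_{k(a)}(t)=\varepsilon\big(X_a(\gamma t)-X_a^\infty\big)e^{-i\Omega_{k(a)}t},\qquad r=\big(\varepsilon g^{-1}\Delta_\varphi,\ \Delta-M\big),$$
with $M=0$ on the passive variables. Suppose $\|r\|_t\le N^{-2/3}\varepsilon$, so that (10) holds. We record the sizes of the terms in the equation for $r$.

- The remainders contribute at most $o(\gamma)\|r\|_t+F$, where $F\preceq N^{-1}\gamma\varepsilon e^{-\gamma t/2}$. The term $F$ also absorbs the drift of the angles of $Z^0$, which contributes $O_N(\delta')(1+t)e^{-\gamma t}$.
- The powers of $g$ in $Y$ and in $r$ make the effect of $Y$ on $\Delta_\varphi$, and of $\Delta_\varphi$ on $\mathcal Q$, of size $o(\gamma)\|r\|_t$.
- $D$ does not change the norm. A shift by $O(N)$ changes the weight by a factor $1+O(g^2)$, so $\mathcal H$ contributes $O(g^2\varepsilon)\|r\|_t=o(\gamma)\|r\|_t$.
- The time dependence of the weight contributes at least $-\frac\gamma{10}\|r\|_t$.
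- $\mathcal Q$ and $\mathcal S$ contribute at most a constant times $\gamma\|r\|_t$. This constant depends only on the toy model.

Therefore
$$\frac d{dt}\|r\|_t\ge-C_*\gamma\|r\|_t-F, \tag{11}$$
where $C_*$ depends only on the toy model.

**Late times.** Let $T_1=\gamma^{-1}\log g^{-2}$. For $t\ge T_1$, the transverse active amplitudes are $O(g^2\varepsilon)$. Up to $o(\gamma)\|r\|_t$, the only couplings left are the source part of $\mathcal H$ and those within source pairs, active or passive.

There are boundedly many source pairs. They are disjoint: for $k\in\mathcal K$, changing the source changes $k\cdot(\beta-k)$ by $\gtrsim N^2$, and the $c_i$ are distinct. By item 3 of Theorem 7.4, they are decoupled from the other modes.

Consider a pair $k,k'$ of type $i$ for $\beta$. Let $be^{i\psi}$, with $0<b\lesssim\gamma$, be the value of $2f_{\ell_i}e^{i\ell_i\cdot\varphi}\xi_\beta$ at $Z^0(t)$. Up to a scalar rotation and the errors above, the vector $(r_k,e^{i\psi}\bar r_{k'})$ evolves by the constant matrix
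$$\begin{pmatrix}-ie/2&-ib\\ ib&ie/2\end{pmatrix},\qquad e=\Omega_k+\Omega_{k'}-\Omega_\beta-\omega\cdot\ell_i .$$

Pass to a subsequence of $N$ along which the number of pairs is constant and all the ratios $b/\gamma$ and $e/\gamma$ converge, the latter possibly to $\pm\infty$. If $|e|/\gamma\to\infty$, the matrix is conjugate to a skew-Hermitian one by matrices tending to the identity. Otherwise it is $\gamma$ times a convergent matrix. Choose $\rho\in(1/4,1/2)$ such that $-\rho$ is not an eigenvalue of any limit.

Let $r^{\rm s}$ be the component of $r$ in the eigendirections whose limiting eigenvalue is less than $-\rho$. Let $r^{\rm c}$ be the rest. In adapted norms, uniformly equivalent to $\|\cdot\|_t$, there is $c>0$ such that, for $t\ge T_1$,
$$\begin{aligned}
\tfrac d{dt}\|r^{\rm s}\|&\le-(\rho+c)\gamma\|r^{\rm s}\|+o(\gamma)\|r\|_t+O(F),\\
\tfrac d{dt}\|r^{\rm c}\|&\ge-(\rho-c)\gamma\|r^{\rm c}\|-o(\gamma)\|r\|_t-O(F).
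\end{aligned}\tag{12}$$

**Shooting.** Put $\Theta(t)=N^{-3/4}\varepsilon e^{-\rho\gamma t}$, so that $F=o(\gamma)\Theta$. At time $T$, take $r^{\rm c}=0$ and $r^{\rm s}$ in the finite-dimensional ball $\|r^{\rm s}\|\le\Theta(T)$. Solve backwards as long as $\|r^{\rm s}\|,\|r^{\rm c}\|\le\Theta$.

By (12), a solution can leave this region only through $\|r^{\rm s}\|=\Theta$, and it does so transversally. If every solution left before reaching $T_1$, the normalized exit point would define a continuous retraction of the ball onto its boundary. Hence some solution $u$ satisfies $\|r\|_t\lesssim\Theta(t)$ on $[T_1,T]$.

Continue it to $t=0$. By (11), the loss is $e^{C_*\gamma T_1}=g^{-2C_*}$. Thus $\|r\|_t\preceq N^{-3/4}\varepsilon$ on $[0,T_1]$. Since $\kappa$ was chosen after $C_*$, this is less than $N^{-2/3}\varepsilon$, which closes the bootstrap. The bounds on $M$ and $r$ give
$$\|u(t)-u'(t)\|_{L^2}\le C'e^{-\gamma't},$$
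with $C'$ independent of $T$ and $u'$.

**The solution $u$ shadows $\mathfrak F$.** Its rows lie in $L'\subset L$. Its actions on $S$ stay within $o(1)$ of $I^*$, and its angles at $t=0$ are within $o(1)$ of those of $z'$. Let $q(t)\in\mathcal T(z^0)$ have the same angles as $u(t)$ on $\operatorname{supp}z^0$.

We have
$$\|\cdot\|_{H^{s_0}}\lesssim(N/g^2)^{s_0}\|\cdot\|_t,\qquad\|\cdot\|_{H^s}\lesssim(N/g^2)^se^{\gamma t/10}\|\cdot\|_t .$$
For small $\kappa$, both $(N/g^2)^{s_0}\varepsilon$ and $(N/g^2)^sN^{-2/3}\varepsilon$ are $o(1)$. By (B1) and the choice of $\delta_1$, it follows that
$$\begin{aligned}
\|u(t)-q(t)\|_{H^{s_0}}&\le\delta/10+o(1),\\
\|u(t)-q(t)\|_{H^s}&\le\delta/10+C_sK\Big(\sum_{a\in\Lambda}\frac{|a|^{2s}}{|\beta_0|^{2s}}X_a(\gamma t)^2\Big)^{1/2}+o(1)\,e^{\gamma t/10},
\end{aligned}$$
where $C_s$ depends only on $s$.

The sum is always at most $25(4J+3)$. Since $\gamma\to0$, there is $T_*$, independent of $N$, such that
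$$e^{-\gamma_0t}\|u(t)-q(t)\|_{H^s}\le\delta/2\qquad(t\ge T_*).$$
For $t\le T_*$ we have $\gamma t=o(1)$. By $4_\Lambda$ and Theorem 2.3, the sum is then at most $26\epsilon_0+o(1)$. Our choice of $\epsilon_0$ gives $\|u(t)-q(t)\|_{H^s}\le\delta/2$ for these times. Finally, $q(0)=\Psi(z^0)+o(1)$ in $H^s$. Hence $u$ shadows $\mathfrak F$ on $[0,T]$. ∎
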